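\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\artanh}{artanh}

\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\ave}[1]{\langle{#1}\rangle}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[The computational threshold of the planar Ising model]
	{Signed loops and the planar Ising model with external fields:
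	 the exact computational threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
	We determine at which temperatures the partition function of the Ising
	model, with couplings of either sign and arbitrary external fields, can be
	approximated efficiently on planar graphs of maximum degree
	$\Delta\in\{3,4,6\}$. The threshold is given by
	$\tanh\beta=\tan(\pi/2\Delta)$. It lies strictly beyond the threshold for
	general graphs, and for $\Delta=4$ it is Onsager's critical point. For
	smaller~$\beta$ there is a deterministic fully polynomial approximation
	scheme, and the Glauber dynamics relaxes in polynomial time. For
	larger~$\beta$ approximation is NP-hard. Both halves rest on the operator
	norm bound for the Kac--Ward matrix, which we apply to the input graph for
	the algorithms and to a dual lattice for the hardness proof.
\end{abstract}

\maketitle

\section{Introduction and main results}
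\label{sec:introduction}

Without an external field, the partition function of the Ising model on a
planar graph can be read off from a determinant that generates signed
loops~\cite{KacWard}. External fields destroy this formula, and make exact
computation NP-hard~\cite{Barahona}. One is then led to ask for an
approximation. We show here that a bound on signed loops, introduced by Kager,
Lis and Meester~\cite{KLM} to locate the critical point of the square lattice
in zero field, also decides at which temperatures such an approximation can be
found.

Let $G=(V,E)$ be a finite simple graph with $n$~vertices and graph
distance~$d$. Given real \emph{couplings} $J=(J_e)_{e\in E}$ and real
\emph{fields} $h=(h_v)_{v\in V}$, the Ising model is the probability
distribution
\begin{equation}
	\label{eqn:Ising}
	P_{J,h}(\sigma)
	= \frac1{Z_{J,h}} \exp\biggl( \sum_{uv\in E} J_{uv}\sigma_u\sigma_v
	+ \sum_{v\in V} h_v\sigma_v \biggr),
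	\qquad \sigma\in\{-1,+1\}^V.
\end{equation}
The normalizing constant $Z_{J,h}$ is the \emph{partition function}, and
expectations are denoted by $\ave{\,\cdot\,}_{J,h}$. The role of the inverse
temperature will be played by an upper bound~$\beta$ on the~$\abs{J_e}$.

When the model is the input of an algorithm, the numbers $e^{2J_e}$ and
$e^{2h_v}$ are rationals written in binary. A \emph{fully polynomial-time
approximation scheme} (FPTAS) is a deterministic algorithm which computes
$\ln Z_{J,h}$ up to a prescribed additive error $\eps\in(0,1)$, in time
polynomial in $1/\eps$ and the size of the input. We shall also study the
\emph{Glauber dynamics}, in which each spin is resampled at rate~$1$ from its
conditional distribution given the other spins. Its \emph{relaxation
time}~$\trel$ is the smallest constant such that
\begin{equation}
	\label{eqn:trel}
	\Var f \leq \trel \sum_{v\in V} \E \Var\bigl( f \mid
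	\sigma_{V\setminus\{v\}} \bigr)
\end{equation}
holds under $P_{J,h}$ for all real functions~$f$ of the spins.

For general graphs of maximum degree~$\Delta$, the dividing line is the
critical point of the $\Delta$-regular tree. If $(\Delta-1)\tanh\beta<1$, the
method of Weitz~\cite{Weitz} gives an FPTAS~\cite{ZLB,SST}, and the Glauber
dynamics is fast~\cite{MosselSly,CLV}. If $(\Delta-1)\tanh\beta>1$, the
antiferromagnet admits no efficient approximation unless
$\mathrm{RP}=\mathrm{NP}$ \cite{SlySun,GSV}. The hard instances are made from
random regular graphs, however, and are far from planar. For planar graphs of
degree at most~$4$, Goldberg, Jerrum and McQuillan~\cite{GJM} proved hardness
for a range of strongly interacting antiferromagnetic systems. This leaves a
wide gap, and as far as we know the planar threshold has not been located for
any $\Delta\geq3$. Our results close the gap for the three degrees that belong
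to a regular tiling of the plane:

\begin{corollary}[Exact computational threshold]
	\label{cor:threshold}
	Let $\Delta\in\{3,4,6\}$, and define $\beta_\Delta$ by
	\begin{equation}
		\label{eqn:betaDelta}
		\tanh\beta_\Delta = \tan\frac{\pi}{2\Delta}.
	\end{equation}
	Consider all Ising models on planar graphs of maximum degree at
	most~$\Delta$, with $\abs{J_e}\leq\beta$ for every edge and with arbitrary
	fields. If $\beta<\beta_\Delta$, their partition functions admit an FPTAS,
	and $\trel$ is bounded by a polynomial in~$n$. If $\beta>\beta_\Delta$, it
	is NP-hard to approximate their partition functions within a factor
	$\exp(n^{1/9})$, and $\trel$ can exceed $\exp(n^{1/9})$.
\end{corollary}

For $\Delta=3,4,6$, the right-hand side of~\eqref{eqn:betaDelta} equals
$1/\sqrt3$, $\sqrt2-1$ and $2-\sqrt3$, against $1/2$, $1/3$ and $1/5$ for
general graphs. These are the critical values of the hexagonal, square and
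triangular lattices. Since trees are planar, the algorithms work at
temperatures where the spins on a distant sphere, taken together, can have a
strong effect on its centre. What persists up to~$\beta_\Delta$ is that the
effect of any \emph{single} spin decays exponentially with the distance.

Several earlier methods go beyond the tree threshold in other circumstances.
Jerrum and Sinclair~\cite{JerrumSinclair} gave a randomized scheme at all
temperatures when the couplings are positive and the fields have a common
sign. Hayes~\cite{Hayes} proved rapid mixing under a condition on the largest
eigenvalue of the graph. For planar graphs this is an improvement when
$\Delta$ is large, but not for the degrees in Corollary~\ref{cor:threshold}.
Yin and Zhang~\cite{YinZhang} showed that on planar graphs, decay of
correlations leads to an FPTAS, and Chen~\cite{Chen} used separators to bound
relaxation times. Our algorithm for the partition function is that
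of~\cite{YinZhang}. What we add is the decay it requires in the whole range
$\beta<\beta_\Delta$, a polynomial bound on~$\trel$ from this decay alone, and
a hardness proof that starts exactly where the decay ends.

In Section~\ref{ssec:loops} we recall the Kac--Ward matrix and state the
condition on the couplings under which we work. The main theorems are in
Section~\ref{ssec:results}. They depend on three correlation bounds, which are
formulated in Section~\ref{ssec:bounds} together with an account of their
origin. These bounds are proved in Section~\ref{sec:bounds}, and the main
theorems in Section~\ref{sec:results}.

\subsection{Signed loops and contractive couplings}
\label{ssec:loops}

Suppose that $G$ is drawn in the plane with straight edges, none of which
contains a vertex in its interior. Edges may cross. A set $F\subset E$ is
\emph{even} if all degrees in $(V,F)$ are even, and $C_F$ is the number of
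crossing pairs of edges in~$F$. For real edge weights $x=(x_e)_{e\in E}$, put
\[
	Z(x) = \sum_{\text{even }F\subset E} (-1)^{C_F} \prod_{e\in F} x_e.
\]
A directed edge~$f$ \emph{follows} a directed edge~$e$ if $f$ starts where $e$
ends and is not the reversal of~$e$. In that case $\angle(e,f)\in(-\pi,\pi)$
denotes the turning angle. The \emph{transition matrix} is indexed by the
directed edges, and has the entries
\[
	\Lambda_{e,f}(x) = \begin{cases}
		x_e \exp\bigl( \frac{i}2\angle(e,f) \bigr) & \text{if $f$
		follows~$e$}, \\
		0 & \text{otherwise}.
	\end{cases}
\]
The traces of its powers are sums over non-backtracking loops, with signs
determined by their winding. We use the Kac--Ward formula in the form
\begin{equation}
	\label{eqn:KacWard}
	Z(x)^2 = \det\bigl( \Id-\Lambda(x) \bigr).
\end{equation}
This is proved in \cite[Theorem~1.9]{KLM}, crossings included, when
$\Lambda(x)$ has spectral radius less than~$1$. It then holds for all~$x$,
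because both sides are polynomials.

The link with the Ising model is the high-temperature expansion. For $S\subset
V$, let $Z_S(x)$ be the sum of $\prod_{e\in F}x_e$ over those $F\subset E$
whose set of vertices of odd degree is~$S$. With $x_e=\tanh J_e$ and
$\sigma_S=\prod_{v\in S}\sigma_v$, we have
\begin{equation}
	\label{eqn:highT}
	Z_{J,0} = 2^n Z_\emptyset(x) \prod_{e\in E}\cosh J_e,
	\qquad
	\ave{\sigma_S}_{J,0} = \frac{Z_S(x)}{Z_\emptyset(x)}.
\end{equation}
For a drawing without crossings, $Z_\emptyset(x)=Z(x)$.

Let $\rho\in(0,1)$. We call the couplings~$J$ \emph{$\rho$-contractive} if
\begin{equation}
	\label{eqn:contractive}
	\sum_{e\ni v} \arctan\Bigl( \frac{\tanh\abs{J_e}}{\rho} \Bigr)
	\leq \frac\pi2 \qquad \text{for every $v\in V$}.
\end{equation}
This property is preserved when vertices or edges are deleted, and when the
$\abs{J_e}$ are decreased. If the degrees are at most~$\Delta$ and
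$\abs{J_e}\leq\beta<\beta_\Delta$, it holds with
$\rho=\tanh\beta/\tanh\beta_\Delta$.

\subsection{Main results on approximation and mixing}
\label{ssec:results}

We begin with the positive results. They need no bound on the degrees.

\begin{theorem}
	\label{thm:FPTAS}
	For every $\rho\in(0,1)$, there is an FPTAS for the partition function of
	Ising models on planar graphs with $\rho$-contractive couplings and
	arbitrary fields.
\end{theorem}

\begin{theorem}
	\label{thm:Glauber}
	For all $\rho\in(0,1)$ and $W<\infty$ there is an exponent~$\kappa$ with
	the following property. If $G$ is planar, $J$ is $\rho$-contractive and
	$\sum_{e\ni v}\abs{J_e}\leq W$ for every~$v$, then $\trel\leq n^\kappa$
	for every choice of fields.
\end{theorem}

By the usual comparison of mixing and relaxation times~\cite{LevinPeres}, the
mixing time is then $O\bigl( n^{\kappa+1}(1+\norm{h}_\infty) \bigr)$.

The negative results hold for very restricted instances.

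\begin{theorem}
	\label{thm:hard}
	Fix $\Delta\in\{3,4,6\}$, $\beta>\beta_\Delta$ and $h_0>0$, with
	$e^{2\beta}$ and $e^{2h_0}$ rational. It is NP-hard to approximate
	$Z_{J,h}$ within a factor $\exp(n^{1/9})$ on planar graphs of maximum
	degree at most~$\Delta$ with $J_e\in\{-\beta,\beta\}$ and
	$h_v\in\{0,h_0\}$. For $\Delta\in\{3,4\}$, this remains true for the
	antiferromagnet, in which $J_e=-\beta$ for all~$e$.
\end{theorem}

\begin{proposition}
	\label{pro:slow}
	For $\Delta\in\{3,4,6\}$ and $\beta>\beta_\Delta$, there are arbitrarily
	large planar graphs of maximum degree~$\Delta$ on which the model with
	$J\equiv\beta$ and $h\equiv0$ has $\trel>\exp(n^{1/9})$.
\end{proposition}

Slow relaxation of lattice ferromagnets at low temperature is a familiar fact,
and we include Proposition~\ref{pro:slow} only because our construction gives
it in a few lines. The four statements together imply
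Corollary~\ref{cor:threshold}. For the hardness part, one first decreases
$\beta$ slightly to make $e^{2\beta}$ rational.

\begin{remark}
	We do not treat the point $\beta=\beta_\Delta$, nor hardness in a field
	that is the same at all vertices. For $\Delta=5$ and $\Delta\geq7$, our
	algorithms still reach the value~\eqref{eqn:betaDelta}, which is beyond
	the tree threshold, but we make no claim that it is optimal there.
\end{remark}

\subsection{The correlation bounds}
\label{ssec:bounds}

The first bound measures the cancellation between signed loops. Below,
$\norm{\cdot}$ is the Euclidean operator norm, and $\Lambda(1)$ is the
transition matrix with all weights equal to~$1$.

\begin{theorem}
	\label{thm:norm}
	Let $G$ be drawn as in Section~\ref{ssec:loops}, and let the weights
	$x_e>0$ satisfy $\sum_{e\ni v}\arctan(x_e/\rho)\leq\pi/2$ at every vertex.
	Let $D$ be the diagonal matrix on directed edges with
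	entries~$\sqrt{x_e}$. Then $\norm{D\Lambda(1)D}\leq\rho$.
\end{theorem}

Signed loops only describe the model in zero field. The second bound compares
an arbitrary model with a ferromagnet, and holds on every finite graph. We
write $\abs{J}$ for the couplings $(\abs{J_e})_{e\in E}$.

\begin{theorem}
	\label{thm:comparison}
	Let $J$, $h$ and $h'$ be arbitrary, and put $g_v=\frac12\abs{h_v-h'_v}$.
	Then for every $w\in V$,
	\[
		\abs{ P_{J,h}(\sigma_w=1) - P_{J,h'}(\sigma_w=1) }
		\leq \ave{\sigma_w}_{\abs{J},g}.
	\]
\end{theorem}

The third bound follows from the first two, and is the only one that is used
in Section~\ref{sec:results}. Put $C_\rho=2/(\rho(1-\rho))$.

\begin{theorem}
	\label{thm:decay}
	Let $G$ be planar, let $J$ be $\rho$-contractive, and let $h$ be
	arbitrary. Then for all $u,v\in V$,
	\[
		\abs{ P_{J,h}(\sigma_v=1\mid\sigma_u=1)
		- P_{J,h}(\sigma_v=1\mid\sigma_u=-1) }
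		\leq C_\rho\, \rho^{d(u,v)},
	\]
	and $\abs{\Cov(\sigma_u,\sigma_v)}$ satisfies the same bound.
\end{theorem}

Let us say where these bounds come from. The observation that the transition
matrix splits into small blocks, one for each vertex, and that the resulting
norm bound reaches the critical point, was made for~$\Z^2$ in
\cite[Theorem~1.10]{KLM}. Theorem~\ref{thm:norm} is the extension of this to
general graphs by Lis~\cite{Lis}, who deduced exponential decay for planar
ferromagnets in zero field. See also~\cite{JosephBoettcher} for the resulting
bound on the critical temperatures of periodic tilings. For positive couplings,
Theorem~\ref{thm:comparison} is the inequality of Ding, Song and
Sun~\cite{DSS}. We need it for couplings of both signs, and prove it by an
induction on the differing fields that is modelled on theirs. We regard these
bounds as tools, and give full proofs to keep the paper self-contained.

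\section{Proofs of the correlation bounds}
\label{sec:bounds}

We first prove the norm bound, then use it for two-point functions in zero
field, and finally pass to arbitrary signs and fields.

\subsection{Bound on the operator norm}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
	A row of $D\Lambda(1)D$ indexed by an edge pointing to~$v$ has nonzero
	entries only in columns indexed by edges leaving~$v$. After a permutation
	of the columns, the matrix therefore becomes block-diagonal, and it is
	enough to bound the block of one vertex~$v$.

	Let the edges leaving~$v$ have directions
	$0\leq\theta_1<\dots<\theta_m<2\pi$ and weights $x_1,\dots,x_m$. A path
	that arrives along edge~$j$ and leaves along edge $l\neq j$ turns through
	the angle $\theta_l-\theta_j-\pi\sgn(l-j)$. Hence the block has entries
	\[
		-i\, e^{-i\theta_j/2} M_{jl}\, e^{i\theta_l/2},
		\qquad \text{where } M_{jl}=\sgn(l-j)\sqrt{x_jx_l},
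	\]
	and its norm is that of~$M$. Since $M$ is real and antisymmetric, we need
	only show that $M\psi=i\lambda\psi$, with $\psi\neq0$ and
	$\lambda\in\R\setminus\{0\}$, implies $\abs\lambda\leq\rho$.

	Put $a_j=\sqrt{x_j}\,\psi_j$ and $R_j=\sum_{l>j}a_l-\sum_{l\leq j}a_l$.
	Then $R_{j-1}-R_j=2a_j$ and $R_m=-R_0$, and the eigenvalue equation
	becomes
	\[
		x_j(R_{j-1}+R_j) = i\lambda(R_{j-1}-R_j).
	\]
	Solving for~$R_j$ gives
	\[
		R_j = \frac{\lambda+ix_j}{\lambda-ix_j}\,R_{j-1}
		= e^{2i\arctan(x_j/\lambda)}\,R_{j-1}.
	\]
	Here $R_0\neq0$, since otherwise all $R_j$, and hence~$\psi$, would
	vanish. So $R_m=-R_0$ forces $\sum_j\arctan(x_j/\abs\lambda)\geq\pi/2$. As
	this sum is strictly decreasing in~$\abs\lambda$, the hypothesis gives
	$\abs\lambda\leq\rho$.
\end{proof}

\subsection{Two-point functions in zero field}

\begin{proposition}
	\label{pro:twopoint}
	If $G$ is planar and $J$ is $\rho$-contractive, then
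	$\ave{\sigma_u\sigma_v}_{\abs{J},0}\leq C_\rho\,\rho^{d(u,v)}$ for all
	$u,v\in V$.
\end{proposition}

\begin{proof}
	We add an edge from $u$ to~$v$ and differentiate in its weight, as in the
	proof of \cite[Theorem~1.6]{KLM}. Delete the edges with $J_e=0$, and put
	$x_e=\tanh\abs{J_e}$. We may assume that $d(u,v)\geq2$, since otherwise
	the bound exceeds~$1$. By F\'ary's theorem, $G$ can be drawn with straight
	edges and no crossings. After a small perturbation, no three vertices are
	collinear.

	Add the segment~$uv$ as a new edge of weight~$t$. Give an old edge~$e$ the
	weight $x'_e=-x_e$ if it crosses the new edge, and $x'_e=x_e$ otherwise.
	In an even set that contains the new edge, these signs cancel the
	factor~$(-1)^{C_F}$. The generating function of the enlarged graph is
	therefore $Z(x')+tZ_{\{u,v\}}(x)$, where both $Z(x')$ and $Z_{\{u,v\}}(x)$
	refer to~$G$.

	Let $\Sigma$ be the diagonal matrix of the signs of the~$x'_e$, and put
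	$T=D\Lambda(1)D$. The transition matrix of~$G$ satisfies
	$\Lambda(x')=D(\Sigma T)D^{-1}$, and $\norm{\Sigma T}\leq\rho$ by
	Theorem~\ref{thm:norm}. Hence $\Id-\Lambda(x')$ is invertible,
	$Z(x')\neq0$, and
	\begin{equation}
		\label{eqn:series}
		Q := \bigl( \Id-\Lambda(x') \bigr)^{-1}\Sigma D^2
		= \sum_{r=0}^\infty D(\Sigma T)^r\Sigma D.
	\end{equation}
	Now apply~\eqref{eqn:KacWard} to the enlarged graph, and take the Schur
	complement with respect to the old edges. This gives
	\[
		\bigl( Z(x')+tZ_{\{u,v\}}(x) \bigr)^2 = Z(x')^2\det(\Id-tR),
	\]
	where $R$ is the $2\times2$ matrix indexed by the two orientations of the
	new edge, with entries
	\[
		R_{a,b} = \sum_{e,f} e^{i\angle(a,e)/2}\, Q_{e,f}\,
		e^{i\angle(f,b)/2}.
	\]
	The sum is over the old directed edges $e$ and~$f$ such that $e$
	follows~$a$ and $b$ follows~$f$. Comparing the coefficients of~$t$, we
	find that $Z_{\{u,v\}}(x)=-\frac12Z(x')\tr R$. Since $\abs{Z(x')}\leq
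	Z(x)$, equation~\eqref{eqn:highT} yields
	\[
		\ave{\sigma_u\sigma_v}_{\abs{J},0} \leq \max_a\abs{R_{a,a}}.
	\]

	The $r$th term of~\eqref{eqn:series} contributes to~$R_{a,a}$ a sum over
	paths of $r+1$ edges between $u$ and~$v$. This contribution vanishes if
	$r<d(u,v)-1$, and in any case its modulus is at most
	\[
		\rho^r \biggl( \sum_{e\ni u}x_e \biggr)^{1/2}
		\biggl( \sum_{e\ni v}x_e \biggr)^{1/2} \leq 2\rho^r.
	\]
	Here we used~\eqref{eqn:contractive} and $\arctan(x_e/\rho)\geq\arctan
	x_e\geq\pi x_e/4$. Summation over $r\geq d(u,v)-1$ completes the proof.
\end{proof}

\subsection{Extension to all signs and fields}

We use the following consequence of the Griffiths
inequalities~\cite{FriedliVelenik}: if all couplings and fields are
nonnegative, then $\ave{\sigma_w}$ is nonnegative and nondecreasing in each
field. It is convenient to work with the odds $o(p)=p/(1-p)$, which satisfy
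\begin{equation}
	\label{eqn:odds}
	o\bigl( (1-q)p \bigr) = o(p)\,\frac{1-q}{1+q\,o(p)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
	We argue by induction on the number of vertices and, for a given graph, on
	the number of vertices at which $h$ and~$h'$ differ. There is nothing to
	prove if $h=h'$. Otherwise, choose $v$ with $h_v\neq h'_v$. By symmetry we
	may assume that $h_v>h'_v$.

	Write $\mu=P_{J,h}$ and $\mu'=P_{J,h'}$. For $t\in\R$, let $\mu_t$
	and~$\mu'_t$ be obtained from these measures by setting the field at~$v$
	equal to~$t$ in both. Put
	\[
		p=\mu(\sigma_v=-1), \qquad p'=\mu'(\sigma_v=1),
	\]
	and define $p_t$ and~$p'_t$ in the same way from $\mu_t$ and~$\mu'_t$. The
	odds $o(p_t)$ and $o(p'_t)$ are proportional to $e^{-2t}$ and~$e^{2t}$,
	respectively. So there is a number $\omega>0$ such that
	\begin{equation}
		\label{eqn:product}
		o(p_t)\,o(p'_t)=\omega^2 \text{ for all $t$},
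		\qquad o(p)\,o(p')=\omega^2e^{-4g_v}.
	\end{equation}

	Let $g^0$ be $g$ with $g_v$ replaced by~$0$, and put
	$m=\ave{\sigma_v}_{\abs{J},g^0}$. We apply the induction hypothesis to the
	spin at~$v$ under $\mu_t$ and~$\mu'_t$, with $t$ chosen so that
	$o(p_t)=o(p'_t)=\omega$. It gives $(1-\omega)/(1+\omega)=1-p_t-p'_t\leq
	m$, that is,
	\begin{equation}
		\label{eqn:omega}
		\omega \geq \omega_0 := \frac{1-m}{1+m}.
	\end{equation}

	As $c$ increases from $1$ to $1/\max(p,p')$, the product $o(cp)\,o(cp')$
	increases continuously from $\omega^2e^{-4g_v}$ to infinity, and so passes
	through~$\omega^2$. Hence there are $q\in(0,1)$ and a new value of~$t$
	such that $p=(1-q)p_t$ and $p'=(1-q)p'_t$. The conditional distribution of
	the other spins given~$\sigma_v$ does not depend on the field at~$v$, and
	therefore
	\begin{equation}
		\label{eqn:mixture}
		\begin{aligned}
		\mu &= q\,\mu(\,\cdot\mid\sigma_v=1)+(1-q)\,\mu_t, \\
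		\mu' &= q\,\mu'(\,\cdot\mid\sigma_v=-1)+(1-q)\,\mu'_t.
		\end{aligned}
	\end{equation}
	By \eqref{eqn:odds}--\eqref{eqn:omega} and the inequality
	$o(p_t)+o(p'_t)\geq2\omega$,
	\[
		e^{-4g_v}
		= \frac{(1-q)^2}{(1+q\,o(p_t))(1+q\,o(p'_t))}
		\leq \Bigl( \frac{1-q}{1+q\omega_0} \Bigr)^2.
	\]
	It follows that $q\leq q_0$, where $q_0\in(0,1)$ solves
	$(1-q_0)/(1+q_0\omega_0)=e^{-2g_v}$.

	The number~$q_0$ plays the part of~$q$ for the ferromagnet. Indeed, the
	odds of the event $\sigma_v=-1$ are $\omega_0$ under $P_{\abs{J},g^0}$ and
	$\omega_0e^{-2g_v}$ under $P_{\abs{J},g}$. So by~\eqref{eqn:odds},
	\[
		\ave{\sigma_w}_{\abs{J},g} = q_0a_1+(1-q_0)a_0,
	\]
	where $a_0=\ave{\sigma_w}_{\abs{J},g^0}$, and $a_1$ is the expectation
	of~$\sigma_w$ under $P_{\abs{J},g}$ conditioned on $\sigma_v=1$.
	Monotonicity in the field at~$v$ gives $a_1\geq a_0$.

	We now compare the probabilities of the event $\sigma_w=1$ term by term
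	in~\eqref{eqn:mixture}. For $\mu_t$ and~$\mu'_t$, they differ by at
	most~$a_0$, by induction. For the two conditioned measures, they differ by
	at most~$a_1$. This is trivial if $w=v$, because then $a_1=1$. If $w\neq
	v$, these measures are Ising models on the graph with $v$ removed, with
	fields $h_u+J_{uv}$ and $h'_u-J_{uv}$ (where $J_{uv}=0$ if $uv\notin E$).
	Half the difference of these fields is at most $g_u+\abs{J_{uv}}$ in
	modulus, so the claim follows by induction and monotonicity. Altogether,
	\[
		\abs{\mu(\sigma_w=1)-\mu'(\sigma_w=1)}
		\leq qa_1+(1-q)a_0 \leq q_0a_1+(1-q_0)a_0.
		\qedhere
	\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
	Let $\delta$ be the difference of the two conditional probabilities. Since
	$\Cov(\sigma_u,\sigma_v)=\delta\Var\sigma_u$, it is enough to
	bound~$\abs\delta$, and we may assume that $u\neq v$. The two conditioned
	measures are Ising models on the graph with $u$ removed, with fields
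	$h_w\pm J_{uw}$. By Theorem~\ref{thm:comparison}, $\abs\delta$ is at most
	the expectation of~$\sigma_v$ under $P_{\abs{J},0}$ conditioned on
	$\sigma_u=1$. By spin-flip symmetry this equals
	$\ave{\sigma_u\sigma_v}_{\abs{J},0}$, and Proposition~\ref{pro:twopoint}
	applies.
\end{proof}

\section{Proofs of our results on approximation and mixing}
\label{sec:results}

Theorem~\ref{thm:decay} is applied to the given graph in Sections
\ref{ssec:FPTAS} and~\ref{ssec:Glauber}, and to a dual graph in
Section~\ref{ssec:lowT}. The reduction that proves Theorem~\ref{thm:hard}
follows in Section~\ref{ssec:reduction}. We shall repeatedly use the fact that
fixing some spins leaves an Ising model on the remaining vertices, with the
same couplings and modified fields.

\subsection{Approximation of the partition function}
\label{ssec:FPTAS}

\begin{proof}[Proof of Theorem~\ref{thm:FPTAS}]
	Following~\cite{YinZhang}, we first approximate the distribution of one
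	spin~$\sigma_v$. Let $B$ be the ball of radius~$r$ around~$v$, and fix the
	spins outside~$B$. Changing one of them, say at~$u$, changes the
	conditional probability of $\sigma_v=1$ by at most $C_\rho\rho^r$. This is
	Theorem~\ref{thm:decay} for the subgraph induced by $B\cup\{u\}$. So if
	$\hat p$ is the conditional distribution of~$\sigma_v$ given that all
	spins outside~$B$ are~$+1$, then
	\[
		\abs{\hat p(s)-P_{J,h}(\sigma_v=s)} \leq nC_\rho\rho^r,
		\qquad s=\pm1.
	\]
	We take $r=O(\ln(2n/\eps))$ so that the right-hand side is at most
	$\eps/(8n)$.

	The ball induces a planar graph of radius at most~$r$. Such a graph has a
	tree decomposition of width~$O(r)$, which can be found in polynomial
	time~\cite{Baker,Eppstein}. Dynamic programming over the decomposition
	computes $\hat p$ exactly, in time $2^{O(r)}$ times a polynomial in the
	size of the input.

	Now list the vertices as $v_1,\dots,v_n$. Having fixed the spins
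	$s_1,\dots,s_{i-1}$ at the first $i-1$ of them, compute in this way an
	approximation~$\hat p_i$ to the conditional distribution~$p_i$
	of~$\sigma_{v_i}$, and choose $s_i$ with $\hat p_i(s_i)\geq\frac12$. Then
	$\abs{\ln\hat p_i(s_i)-\ln p_i(s_i)}\leq\eps/(2n)$. Since
	$P_{J,h}(s)=\prod_ip_i(s_i)$, we obtain $\ln P_{J,h}(s)$ up
	to~$\eps/2$. The exponent in~\eqref{eqn:Ising} can be evaluated at~$s$ to
	the same accuracy, and this gives $\ln Z_{J,h}$ up to~$\eps$.
\end{proof}

\subsection{Glauber dynamics}
\label{ssec:Glauber}

Balls in~$G$ may grow faster than the correlations decay, so the bound of
Theorem~\ref{thm:decay} need not be summable over the graph. It is summable
along a shortest path, however, and two shortest paths suffice to split a
planar graph. We show that cutting the graph along these paths costs only a
constant factor in~$\trel$. The cutting is done by stochastic localization, in
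the manner of~\cite{EKZ,ChenEldan}; see also~\cite{BauerschmidtDagallier}.

\begin{proof}[Proof of Theorem~\ref{thm:Glauber}]
	Put
	\[
		K = 8C_\rho W\rho^{-2}\sum_{r=0}^\infty(2r+1)\rho^r,
		\qquad \kappa=K/\ln(3/2).
	\]
	We use induction on~$n$. For $n=1$ we have $\trel=1$. The relaxation time
	of a product measure is the largest relaxation time of its factors, so we
	may assume that $G$ is connected and $n\geq2$.

	For any rooted spanning tree of a planar graph, there are two tree paths
	from the root whose removal leaves components of at most $2n/3$ vertices
	each (see the proof of \cite[Lemma~2]{LiptonTarjan}). We apply this to a
	breadth-first search tree, so that both paths are shortest paths in~$G$.
	Let $S$ be their vertex set. A ball of radius~$r$ contains at most $2r+1$
	vertices of a shortest path, and hence
	\begin{equation}
		\label{eqn:geodesic}
		\sum_{s\in S}\rho^{d(u,s)} \leq 2\sum_{r=0}^\infty(2r+1)\rho^r
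		\qquad \text{for all $u\in V$}.
	\end{equation}

	Let $E_S$ be the set of edges with $J_e\neq0$ that have an endpoint
	in~$S$, and choose such an endpoint~$s(e)$ for each of them. Define a
	vector $\xi=\xi(\sigma)\in\R^{E_S}$ by
	\[
		\xi_e = \sqrt{\abs{J_e}}\, \bigl( \sigma_u+\sgn(J_e)\,\sigma_v \bigr),
		\qquad e=uv,\ u=s(e).
	\]
	Note that $\frac12\xi_e^2=\abs{J_e}+J_e\sigma_u\sigma_v$. Sample $\sigma$
	from~$P_{J,h}$, and put $y_t=t\xi+B_t$, where $B$ is an independent
	standard Brownian motion in~$\R^{E_S}$. The conditional
	distribution~$\mu_t$ of~$\sigma$ given the path of~$y$ up to time~$t$ is
	proportional to
	\[
		P_{J,h}(\sigma)\exp\bigl( y_t\cdot\xi-\tfrac t2\abs{\xi}^2 \bigr).
	\]
	Thus $\mu_t$ is an Ising model with random fields, in which the couplings
	on~$E_S$ have been multiplied by $1-t$. For $t\in[0,1]$, its couplings are
	still $\rho$-contractive.

	Write $\Var_t$ and $\Cov_t$ for variance and covariance under~$\mu_t$. By
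	Theorem~\ref{thm:decay},
	\[
		\abs{\Cov_t(\xi_e,\xi_{e'})}
		\leq 4C_\rho\sqrt{\abs{J_eJ_{e'}}}\; \rho^{d(s(e),s(e'))-2}.
	\]
	The Schur test with weights $\sqrt{\abs{J_e}}$, together
	with~\eqref{eqn:geodesic}, shows that the covariance matrix of~$\xi$ has
	norm at most
	\[
		\max_{e\in E_S} \sum_{e'\in E_S} 4C_\rho\abs{J_{e'}}\,
		\rho^{d(s(e),s(e'))-2} \leq K.
	\]
	By the Cauchy--Schwarz inequality, the vector $\Cov_t(f,\xi)$ then
	satisfies $\abs{\Cov_t(f,\xi)}^2\leq K\Var_tf$ for every function~$f$.

	It\^o's formula gives $d\mu_t(f)=\Cov_t(f,\xi)\cdot d\tilde B_t$, where
	$\tilde B_t=y_t-\int_0^t\mu_s(\xi)\,ds$ is a Brownian motion in the
	filtration of~$y$. Since $\E\mu_t(f^2)$ is constant, it follows that
	\[
		\frac{d}{dt}\,\E\Var_tf = -\E\abs{\Cov_t(f,\xi)}^2
		\geq -K\,\E\Var_tf.
	\]
	Therefore $\Var f\leq e^K\,\E\Var_1f$.

	Under~$\mu_1$, the spins in~$S$ are isolated. So $\mu_1$ is a product of
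	models with at most $2n/3$ vertices each, and by induction its relaxation
	time is at most $(2n/3)^\kappa$. We apply~\eqref{eqn:trel} to~$\mu_1$ and
	take expectations. Since $e^K(2n/3)^\kappa=n^\kappa$, the result is
	\[
		\Var f \leq n^\kappa \sum_{v\in V} \E\Var\bigl( f \mid
		\sigma_{V\setminus\{v\}},\,y_1 \bigr).
	\]
	Dropping the conditioning on~$y_1$ can only increase the expected
	variances. Hence $\trel\leq n^\kappa$.
\end{proof}

\subsection{Low-temperature boundary spins}
\label{ssec:lowT}

For the rest of the paper, $\Delta\in\{3,4,6\}$ and $\beta>\beta_\Delta$ are
fixed, and all constants may depend on them. By ``the lattice'' we mean the
regular tiling with vertex degree~$\Delta$. Its faces have $\Delta^*$ sides,
where $1/\Delta+1/\Delta^*=1/2$. Put $x=\tanh\beta$, and define the dual
coupling~$\beta^*$ by $e^{-2\beta^*}=x$. Then
\begin{equation}
	\label{eqn:dual}
	\tanh\beta^* = \frac{1-x}{1+x}
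	= \tan\Bigl( \frac\pi4-\arctan x \Bigr)
	< \tan\frac{\pi}{2\Delta^*}.
\end{equation}
So the constant couplings~$\beta^*$ on the dual lattice are $\rho$-contractive
for some $\rho<1$. This is the reason why our positive and negative results
meet.

We use~\eqref{eqn:dual} to show that widely spaced boundary spins of a large
piece of the lattice behave as independent noisy copies of one random sign.
For $m\in[0,1]^k$, define a distribution on $\{-1,+1\}^k$ by
\begin{equation}
	\label{eqn:nu}
	\nu_m(\sigma_1,\dots,\sigma_k)
	= \frac12\sum_{s=\pm1}\prod_{i=1}^k \frac{1+s\,m_i\sigma_i}2.
\end{equation}

\begin{proposition}
	\label{pro:gadget}
	There is a $c>0$ such that for every sufficiently large even~$k$, there
	are a subgraph~$B$ of the lattice with $O(k^8)$ vertices, \emph{terminals}
	$t_1,\dots,t_k$ lying in this order on the boundary of its outer face, and
	a vector $m\in[c,1]^k$, with the following properties.
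	\begin{enumerate}
		\item Each terminal has degree less than~$\Delta$ in~$B$. If
			$\Delta\in\{3,4\}$, all terminals belong to the same class of the
			bipartite graph~$B$.
		\item In the Ising model on~$B$ with $J\equiv\beta$ and $h\equiv0$,
			the distribution of the terminal spins is within total variation
			distance $e^{-ck^3}$ of~$\nu_m$.
		\item Let $Z_B$ be the partition function of this model. If
			$e^{2\beta}$ is rational, then in time polynomial in~$k$ one can
			construct $B$ and compute $\ln Z_B$ and all $\ln m_i$ up to an
			error~$1/k$.
	\end{enumerate}
\end{proposition}

\begin{proof}
	Put $\ell=k^3$ and $L=(k+1)\ell$. Let $B$ consist of the faces in an
	$L\times L$ rhombus, that is, of $L^2$ hexagons, $L^2$ squares or $2L^2$
	triangles. Its outer face is bounded by a simple cycle. Along one side of
	the rhombus there is a row of at least $L-1$ vertices of degree less
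	than~$\Delta$, each obtained from the previous one by the same translation
	of the lattice. We select $k$ of them, $\ell$ translations apart, as
	terminals. Since $\ell$ is even, (1) holds. The terminals divide the
	boundary cycle into arcs $A_1,\dots,A_k$ of at least $\ell$ edges each,
	where $A_i$ runs from $t_i$ to~$t_{i+1}$. Indices are taken modulo~$k$.

	Let $B^*$ be the subgraph of the dual lattice induced by the bounded faces
	of~$B$. For a boundary edge~$e$, let $e^*$ be the bounded face next to it.
	The boundary cycle follows the sides of a rhombus whose angles do not
	depend on~$L$, and edges of~$B^*$ have bounded length. Hence there is a
	constant~$C_0$ such that any two boundary edges $e$ and~$f$ are at most
	$C_0(1+d(e^*,f^*))$ steps apart along the cycle.

	For $\tau\in[-1,1]^k$, consider the Ising model on~$B^*$ whose
	log-partition function is
	\[
		\Phi(\tau) = \ln\sum_\eta \exp\biggl( \beta^*\sum_{ab\in
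		E(B^*)}\eta_a\eta_b + \beta^*\sum_{i=1}^k\tau_i\sum_{e\in
		A_i}\eta_{e^*} \biggr).
	\]
	Let $S$ be a set of terminals of even size. Choose $\tau\in\{-1,+1\}^k$
	with $\tau_{i-1}\neq\tau_i$ exactly when $t_i\in S$, and place the
	sign~$\tau_i$ on the outer side of~$A_i$. Mapping $\eta$ to the set~$F$ of
	edges of~$B$ that separate unequal signs gives a bijection onto the edge
	sets whose vertices of odd degree form~$S$. The summand above equals
	$e^{\beta^*\abs{E(B)}}x^{\abs{F}}$. We thus obtain the Kramers--Wannier
	relations
	\begin{equation}
		\label{eqn:duality}
		Z_S(x) = e^{\Phi(\tau)-\beta^*\abs{E(B)}},
		\qquad
		\ave{\sigma_S} = e^{\Phi(\tau)-\Phi(1,\dots,1)},
	\end{equation}
	where the second one follows from the first and~\eqref{eqn:highT}.

	The mixed derivatives of~$\Phi$ are sums of covariances:
	\[
		\partial_i\partial_j\Phi(\tau)
		= (\beta^*)^2\sum_{e\in A_i}\sum_{f\in A_j}
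		\Cov(\eta_{e^*},\eta_{f^*}).
	\]
	They are nonnegative by the FKG inequality~\cite{FriedliVelenik}.
	By~\eqref{eqn:dual} and Theorem~\ref{thm:decay}, a pair of edges $r$ steps
	apart along the cycle has covariance at most $C_\rho\rho^{r/C_0-1}$. For
	$i\neq j$ there are at most $2r$ such pairs, and if the two arcs are not
	neighbours, there are none with $r\leq\ell$. So there are constants
	$C_1,c_1>0$ such that, for all~$\tau$ and all $i\neq j$,
	\begin{equation}
		\label{eqn:mixed}
		0\leq\partial_i\partial_j\Phi(\tau) \leq \begin{cases}
			C_1 & \text{if $j=i\pm1$}, \\
			C_1e^{-c_1\ell} & \text{otherwise}.
		\end{cases}
	\end{equation}

	On $\{-1,+1\}^k$, write $\Phi(\tau)=\sum_I\hat\Phi(I)\prod_{i\in
	I}\tau_i$, the sum being over the subsets~$I$ of $\{1,\dots,k\}$. Since
	$\Phi(-\tau)=\Phi(\tau)$, only sets of even size occur. For $i\neq j$ we
	have
	\begin{equation}
		\label{eqn:difference}
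		\frac14\sum_{\tau_i,\tau_j=\pm1}\tau_i\tau_j\Phi(\tau)
		= \frac14\int_{-1}^1\!\int_{-1}^1
		\partial_i\partial_j\Phi(\tau)\,d\tau_i\,d\tau_j.
	\end{equation}
	Together with~\eqref{eqn:mixed}, this shows that
	$b_i:=\hat\Phi(\{i-1,i\})$ lies in $[0,C_1]$. Every other nonempty set~$I$
	of even size contains two indices that are not neighbours, so that
	$\abs{\hat\Phi(I)}\leq C_1e^{-c_1\ell}$.

	Put $m_i=e^{-2b_i}\in[e^{-2C_1},1]$. By~\eqref{eqn:duality}, for $S$ of
	even size,
	\[
		\Bigl\lvert \ln\ave{\sigma_S}-\ln\prod_{t_i\in S}m_i \Bigr\rvert
		\leq 2^{k+1}C_1e^{-c_1\ell}.
	\]
	Both $\ave{\sigma_S}$ and the product lie in $(0,1]$, so the same bound
	holds without the logarithms. The product is the expectation
	of~$\sigma_S$ under~$\nu_m$. For $S$ of odd size, both expectations
	vanish. Fourier inversion now bounds the total variation distance by
	$4^kC_1e^{-c_1k^3}$, which gives~(2).

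	Finally, if $e^{2\beta}$ is rational, then so is~$e^{2\beta^*}$, and
	Theorem~\ref{thm:FPTAS} approximates $\Phi$ at any point of $\{-1,+1\}^k$.
	The value at $(1,\dots,1)$ yields $\ln Z_B$, by \eqref{eqn:highT}
	and~\eqref{eqn:duality}. Four values yield the left-hand side
	of~\eqref{eqn:difference} for $j=i-1$, with the remaining coordinates
	equal to~$1$. This quantity is the sum of $\hat\Phi(I)$ over all
	$I\supset\{i-1,i\}$, and so differs from~$b_i$ by at most
	$2^kC_1e^{-c_1\ell}$. This proves~(3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:slow}]
	On the graph~$B$, let $M$ be the sum of the terminal spins, and put
	$f=\sgn M$. Since $m_i\geq c$, Hoeffding's inequality and
	Proposition~\ref{pro:gadget}(2) show that the event $\abs{M}\leq2$ has
	probability at most $e^{-c'k}$, for some $c'>0$ and all large~$k$. By
	symmetry $f$ has mean~$0$, so $\Var f\geq\frac12$. Flipping a spin can
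	change~$f$ only if the spin is at a terminal and $\abs{M}\leq2$. The sum
	in~\eqref{eqn:trel} is therefore at most $4ke^{-c'k}$. Hence $\trel\geq
	e^{c'k}/(8k)$, while $n=O(k^8)$.
\end{proof}

\subsection{Reduction from independent sets}
\label{ssec:reduction}

We let the hidden sign~$s$ in~\eqref{eqn:nu} act as a single spin, to which
strong couplings and fields can be applied through the terminals. The use of
such gadgets goes back to Sly~\cite{Sly} and, for planar graphs,
to~\cite{GJM}. Independent sets are encoded as ground states, as
in~\cite{Barahona}.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
	It is NP-hard to find the size $\alpha(H)$ of a largest independent set in
	a planar graph~$H$ of maximum degree at most~$3$ \cite{GareyJohnson}. Let
	$H$ be such a graph. We may assume that it has no isolated vertices and
	that its number of vertices~$N$ is large. For $s\in\{-1,+1\}^{V(H)}$, put
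	\[
		U(s) = \sum_{a\in V(H)}(\deg a-1)s_a-\sum_{ab\in E(H)}s_as_b.
	\]
	If the set $I=\{a\colon s_a=-1\}$ spans $e(I)$ edges, then
	\[
		U(s) = 2\abs{I}-4e(I)+\abs{E(H)}-N.
	\]
	Removing from~$I$ an endpoint of such an edge increases~$U$. Therefore
	\begin{equation}
		\label{eqn:maxU}
		\max_sU(s) = 2\alpha(H)+\abs{E(H)}-N.
	\end{equation}

	With $c$ as in Proposition~\ref{pro:gadget}, fix a rational $c_2>0$ that
	is smaller than both $c^2x$ and $c\tanh h_0$. Put
	$k=4\lceil2N^2/c_2\rceil$. In a plane drawing of~$H$, replace each
	vertex~$a$ by a copy~$B_a$ of~$B$, and split its terminals into four
	consecutive groups of size~$k/4$. Assign the first $\deg a$ groups to the
	edges at~$a$, in their cyclic order, and reserve the last group for the
	field. For each edge~$ab$ of~$H$, the two groups assigned to it can be
	matched by $k/4$ parallel curves that follow~$ab$. We call these curves
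	\emph{links}. They can all be drawn without crossings.

	The graph~$G$ will consist of the copies~$B_a$, with coupling~$\beta$, and
	a selection of the links, with coupling~$-\beta$. The field will be $h_0$
	on a selection of the reserved terminals, and $0$ elsewhere. For any
	selection, $G$ is planar, has maximum degree at most~$\Delta$, and has
	$n=O(Nk^8)=O(N^{17})$ vertices.

	To make the selection, associate the number $y=xm_im_j$ with a link
	between copies of $t_i$ and~$t_j$, and the number $y=m_i\tanh h_0$ with a
	reserved copy of~$t_i$. Call $\artanh y$ the \emph{strength} of the link
	or terminal. Each strength lies between $c_2$ and $\max(\beta,h_0)$, so
	the strengths in a full group add up to at least~$2N^2$. By
	Proposition~\ref{pro:gadget}(3), each of them can be computed up
	to~$O(1/k)$. Adding links and terminals one at a time, we can therefore
	arrange in polynomial time that the total strength~$K_{ab}$ selected for
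	each edge, and the total strength~$K_a$ selected for each vertex, satisfy
	\begin{equation}
		\label{eqn:strengths}
		K_{ab}=N^2+O(1), \qquad K_a=(\deg a-1)N^2+O(1).
	\end{equation}

	The partition function of this model is $Z_{J,h}=Z_B^N\,\E Y$. Here the
	expectation refers to independent zero-field models on the~$B_a$, and
	\[
		Y = \prod_{\text{selected links }uv}e^{-\beta\sigma_u\sigma_v}
		\prod_{\text{selected terminals }v}e^{h_0\sigma_v}.
	\]
	The variable~$Y$ depends only on terminal spins, and $\abs{\ln
	Y}\leq(\beta+h_0)kN$. Replacing the terminal distribution of each copy
	by~$\nu_m$ thus causes a relative error in~$\E Y$ of at most
	\[
		N\exp\bigl( -ck^3+2(\beta+h_0)kN \bigr).
	\]
	This is less than~$\frac12$, since $k\geq N$ and $N$ is large.

	After the replacement, condition on the hidden signs~$s_a$
	in~\eqref{eqn:nu}. The terminal spins are then independent, and the spin
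	at the copy of~$t_i$ in~$B_a$ has mean~$s_am_i$. No terminal occurs in two
	factors of~$Y$. A selected link between $B_a$ and~$B_b$ therefore
	contributes the factor $(1-ys_as_b)\cosh\beta$, and a selected terminal
	of~$B_a$ contributes $(1+ys_a)\cosh h_0$. Using $1\pm
	y=\sqrt{1-y^2}\,e^{\pm\artanh y}$, we arrive at
	\[
		\ln Z_{J,h} = \Gamma+\ln\sum_s\exp\biggl( \sum_aK_as_a
		-\sum_{ab}K_{ab}s_as_b \biggr)+O(N),
	\]
	where
	\begin{multline*}
		\Gamma = N\ln Z_B
		+\sum_{\text{selected links}}\ln\bigl( \sqrt{1-y^2}\cosh\beta \bigr)
		\\
		+\sum_{\text{selected terminals}}\ln\bigl( \sqrt{1-y^2}\cosh h_0
		\bigr).
	\end{multline*}
	The number~$\Gamma$ can be computed up to~$O(N)$, by
	Proposition~\ref{pro:gadget}(3). The sum over~$s$ has $2^N$ terms, so
	\eqref{eqn:maxU} and~\eqref{eqn:strengths} give
	\[
		\ln Z_{J,h} = \Gamma+N^2\bigl( 2\alpha(H)+\abs{E(H)}-N \bigr)+O(N).
	\]
	Since $n^{1/9}=O(N^{17/9})=o(N^2)$, knowledge of $\ln Z_{J,h}$ up to an
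	error~$n^{1/9}$ determines the integer~$\alpha(H)$.

	Finally, let $\Delta\in\{3,4\}$. In every~$B_a$, reverse the spins in the
	bipartition class that contains no terminals. This change of variables
	turns all couplings inside the copies into~$-\beta$, and leaves the links,
	the fields and the partition function as they were. The instance has then
	become an antiferromagnet.
\end{proof}

\end{document}
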